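\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\def\co{\colon\thinspace}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ad}{\operatorname{ad}}

\title[Retracts of homotopy Lie algebras]{On the retracts of homotopy Lie algebras of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to retracts, the rational homotopy Lie algebras of simply connected finite complexes. The only condition is that the multiplication table be cut out by linear systems which a Turing machine can write down in linear space. The homotopy Lie algebra of a finite complex satisfies this condition. Conversely, a graded Lie algebra satisfying it is a retract of the homotopy Lie algebra of a finite complex of dimension at most $16$, and it embeds in a quadratic Lie algebra. This gives a graded form of Higman's embedding theorem. It also gives one finite complex whose homotopy Lie algebra has all the others as retracts, after a rescaling of degrees.
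\end{abstract}

\maketitle

\section{Introduction}
By Quillen \cite{Qui69}, every positively graded Lie algebra over $\Q$ is the homotopy Lie algebra $L_X=\pi_*(\Omega X)\otimes\Q$ of a simply connected space $X$. It is much harder to say what happens when $X$ is a finite complex. An infinite-dimensional abelian Lie algebra never occurs, because the radical of $L_X$ is finite-dimensional \cite{FHJLT88}, and yet $L_X$ need not be finitely generated \cite{Lem74}. It is a basic problem to find which Lie algebras do occur (compare \cite{FHT82}), or equivalently which Hopf algebras are Pontryagin algebras $H_*(\Omega X;\Q)=UL_X$.

For polyhedral products over flag complexes the answer is explicit. Their Pontryagin algebras are graph products, whose structure and homology are described by Cai \cite{Cai23}. For general finite complexes the main source of examples has been Lemaire's construction \cite{Lem74}, which realizes any \emph{finitely presented} Lie algebra as a retract of some $L_X$. It underlies Anick's irrational Poincar\'e series \cite{Ani82} and his undecidability theorems \cite{Ani85}.

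Here we solve the realization problem up to retracts. Call a graded Lie algebra \emph{linearly bounded} if its multiplication table in degree $n$ is cut out by a linear system, of size $2^{O(n)}$, whose coefficients can be computed in space $O(n)$ (see Definition \ref{def:lb}). We prove that, as $X$ runs through the simply connected finite complexes,
\[
\{L_X\}\ \subset\ \{\text{linearly bounded Lie algebras}\}\ \subset\ \{\text{retracts of the } L_X\}.
\]
Complexes of dimension at most $16$ suffice on the right. Moreover, every linearly bounded Lie algebra embeds in a finitely presented quadratic one (see Theorem \ref{thm:main}). Finite generation is not assumed in these statements.

For a finitely generated graded Lie algebra $L$, it follows that $L$ embeds in a finitely presented graded Lie algebra if and only if its relations are cut out by such linear systems. It also follows that $L$ is a retract of some $L_X$ as soon as it is a subalgebra of some $L_X$ (see Corollary \ref{cor:fg}). The second statement has no counterpart for finitely presented Lie algebras, whose retracts are finitely presented.

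Another consequence is the existence of universal complexes (see Theorem \ref{thm:univ}). Write $L^{(q)}$ for $L$ with all degrees multiplied by an odd number $q$. There is one finite complex whose homotopy Lie algebra has $L_X^{(q)}$ as a retract, for every finite $X$ and all large odd $q$. If only an embedding is required, a $4$-complex or a closed $6$-manifold will do, and these two dimensions are the least possible. This may be compared with the theorem of Anick and Gulliksen \cite{AG85}, which reduces the Poincar\'e series of $\Omega X$ to that of a $4$-complex.

The models for our embedding theorem are Higman's theorem \cite{Hig61}, its version for associative algebras by Belyaev \cite{Bel78}, and its refinement in terms of complexity by Birget, Ol'shanskii, Rips and Sapir \cite{BORS02}. For ungraded Lie algebras see \cite{Chi11}. In the graded case Blumer \cite[Theorem 2.14]{Blu24} embeds finitely presented Lie algebras in quadratic ones. Bounds on complexity were recently used in \cite{LLL26} to exclude certain radii of convergence of loop space series. We do not decide which Lie algebras are \emph{equal} to some $L_X$: our complexes have much more homotopy than the prescribed retract.

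The proofs take place over a graph product, namely a product of free Lie algebras. Two factors serve as the stacks of a machine, an idea that goes back to Mihailova \cite{Mih58}. To pass from subalgebras to retracts we use an extension with finitely generated but infinitely related kernel, in the spirit of Rips \cite{Rip82}. Its relations produce new indecomposable homotopy classes, and the given Lie algebra is built on these.

Section \ref{sec:lb} states the main theorem and proves that $L_X$ is linearly bounded. Section \ref{sec:mod} encodes a multiplication table in a module over a graph product. The embedding is constructed in Section \ref{sec:emb}, the retraction in Section \ref{sec:ret}, and the universal complexes in Section \ref{sec:univ}. Section \ref{sec:app} is an appendix that replaces Turing machines by finite automata.

\section{On linearly bounded Lie algebras}\label{sec:lb}
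We work over $\Q$ with the Koszul sign rule. Lie algebras, differential or not, are graded and concentrated in degrees $\geq1$. Maps preserve degrees unless stated otherwise. We write $T(W)$ for the tensor algebra on $W$, and $\LL(W)\subset T_+(W)$ for the free Lie algebra. A Lie algebra is \emph{quadratic} if it has a finite presentation with generators of degree $1$ and relations of degree $2$.

Finite complexes are always simply connected. We use Quillen's theory in the following form (see \cite[\S\S22, 24]{FHT01}). A finite complex $X$ has a model $(\LL(W),d)$, with $W$ finite-dimensional, whose homology is $L_X$. Conversely, suppose that the Chevalley--Eilenberg homology of a dg Lie algebra is finite-dimensional and vanishes above degree $m$. Then this dg Lie algebra is quasi-isomorphic to the model of a finite complex of dimension at most $m$.

\begin{defin}\label{def:coded}
A \emph{coded space} is a graded vector space $V=\bigoplus_{n\geq1}V_n$ with bases of the $V_n$ consisting of binary strings of length $O(n)$, such that one Turing machine, given $n$ and a string, decides membership in the basis in space $O(n)$.

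A linear map of coded spaces is \emph{effective} if its matrix entries are integers and one Turing machine, given $n$ and two basis elements of degree $n$, writes the corresponding entry in binary in space $O(n)$, output included.

A subspace of a coded space $V$ is \emph{definable} if it equals $f(\ker g)$ for effective maps $f\co V'\to V$ and $g\co V'\to V''$.
\end{defin}

Direct sums and tensor products of coded spaces are coded. Sums, tensor products and transposes of effective maps are effective. So are composites, because a sum of $2^{O(n)}$ products of integers with $O(n)$ digits can be accumulated in space $O(n)$.

\begin{defin}\label{def:lb}
A Lie algebra $L$ is \emph{linearly bounded} if there are a coded space $V$ and a linear surjection $p\co V\to L$ such that the map
\[
V\oplus(V\otimes V)\to L,\qquad (v,\,x\otimes y)\mapsto p(v)+[p(x),p(y)],
\]
has definable kernel.
\end{defin}

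\begin{thm}\label{thm:main}
\begin{enumerate}
\item For every finite complex $X$, the Lie algebra $L_X$ is linearly bounded.
\item Every linearly bounded Lie algebra embeds in a quadratic Lie algebra.
\item Every linearly bounded Lie algebra is a retract of $L_X$ for a finite complex $X$ of dimension at most $16$.
\end{enumerate}
\end{thm}

We have not tried to optimize the number $16$. Parts (2) and (3) are proved in Sections \ref{sec:emb} and \ref{sec:ret}. For part (1) we need two lemmas. Give each coded space the inner product for which its basis is orthonormal.

\begin{lem}\label{lem:closure}
The class of definable subspaces is closed under images and preimages by effective maps, direct sums, tensor products, sums, intersections and orthogonal complements.
\end{lem}
\begin{proof}
Let $I=f(\ker g)$. Images and direct sums are clear. The preimage $h^{-1}(I)$ is the projection of the kernel of $(v,u)\mapsto(hv-fu,gu)$. For tensor products, $\ker g\otimes\ker g'$ is the kernel of $(g\otimes1,1\otimes g')$. The sum $I+I'$ is an image of $I\oplus I'$, and $I\cap I'$ is its preimage under the diagonal. Finally $I^{\perp}=(f^t)^{-1}(\im g^t)$.
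\end{proof}

\begin{lem}\label{lem:subq}
Let $V$ be a coded space with an effective Lie bracket $b\co V\otimes V\to V$. If $Z\subset V$ is a definable subalgebra and $B$ is a definable ideal of $Z$, then $Z/B$ is linearly bounded.
\end{lem}
\begin{proof}
Let $p$ be the orthogonal projection onto $Z$, followed by the quotient map. Put $Z'=Z\oplus(Z\otimes Z)$. The orthogonal projection onto $Z\otimes Z$ is the tensor square of the one onto $Z$. Hence the kernel in Definition \ref{def:lb} is
\[
(Z')^{\perp}+\bigl(Z'\cap(1,b)^{-1}(B)\bigr),
\]
which is definable by Lemma \ref{lem:closure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
Let $(\LL(W),d)$ be a model of $X$. The words in a basis of $W$ make $V=T_+(W)$ a coded space, and the commutator is effective. The subspace $\LL(W)$ is the image of the effective map
\begin{equation}\label{eq:bracketing}
w_1\cdots w_k\mapsto[w_1,[\ldots,[w_{k-1},w_k]\ldots]].
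\end{equation}
After multiplying $d$ by an integer we may assume that it has integer coefficients. It is then effective, once its source or its target is regraded by one. Apply Lemma \ref{lem:subq} to $Z=\LL(W)\cap\ker d$ and $B=d\,\LL(W)$.
\end{proof}

We recall Lemaire's construction. If $H=\LL(W)/(R)$ is a finite presentation, consider $\LL(W\oplus sR)$ with $d(sr)=r$. Its homology is graded by the number of letters from $sR$, and the part of weight zero is $H$. So $H$ is a retract of $L_X$ for a finite complex $X$. If $H$ is quadratic, then $X$ has cells only in dimensions $0$, $2$ and $4$.

\begin{cor}\label{cor:fg}
For a finitely generated Lie algebra $L$ the following are equivalent.
\begin{enumerate}
\item[(a)] $L$ is a retract of $L_X$ for some finite complex $X$.
\item[(b)] $L$ embeds in $L_X$ for some finite complex $X$.
\item[(c)] $L$ embeds in a finitely presented Lie algebra.
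\item[(d)] $L\cong\LL(W)/(R)$, where $W$ is finite-dimensional and $R\subset\LL(W)$ is definable in $T_+(W)$.
\item[(e)] $L$ is linearly bounded.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{thm:main} shows that (e) implies (a) and (c). Each of these implies (b), the second by Lemaire's construction.

Assume (b), and let $(\LL(W'),d)$ be a model of $X$. Represent suitable multiples of generators of $L$ by cycles with integer coefficients. These cycles define an effective algebra map $\phi\co T_+(W)\to T_+(W')$. The ideal of all relations of $L$ is $\LL(W)\cap\phi^{-1}(d\,\LL(W'))$, which is definable. This gives (d).

Assume (d). The ideal $I=R+T_+R+RT_++T_+RT_+$ of $T=T(W)$ is definable, and $L=\LL(W)/(\LL(W)\cap I)$ by the Poincar\'e--Birkhoff--Witt theorem. Lemma \ref{lem:subq} gives (e).
\end{proof}

\begin{exm}
Let $a_n\geq 0$ be integers that can be written in binary in space $O(n)$. The abelian Lie algebra with $\dim L_n=a_n$ is linearly bounded, so it is a retract of some $L_X$. Finitely generated free solvable Lie algebras satisfy (d), so they are retracts as well.

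For a set $\mathcal W$ of words in $a,b$, consider
\[
L_{\mathcal W}=\langle a,b,c,z\mid \ad(cw)z=0,\ w\in\mathcal W\rangle,
\]
with generators of degree one. Putting $T=T(a,b,c)$, we have $L_{\mathcal W}=\LL(a,b,c)\ltimes\LL(Tz/Tc\mathcal Wz)$. Thus $\ad(cw)z$ vanishes exactly when $w\in\mathcal W$. If $\mathcal W$ is decidable in linear space, then $L_{\mathcal W}$ is a retract of some $L_X$. If $L_{\mathcal W}$ embeds in some $L_X$, then its ideal of relations is definable, and Gaussian elimination decides $\mathcal W$ in time $2^{O(n)}$. By the time hierarchy theorem \cite{HU79}, some $L_{\mathcal W}$ has solvable word problem and embeds in no $L_X$.
\end{exm}

\section{Modules over a graph product of free algebras}\label{sec:mod}
In Sections \ref{sec:mod}--\ref{sec:ret} we fix a linearly bounded Lie algebra $L$, with $p\co V\to L$ as in Definition \ref{def:lb}. All alphabets are finite and their letters have degree one.

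By grouping binary digits into blocks and padding, we write each basis element of $V_n$ as a word of length exactly $n$ in a fixed alphabet. Then we double the alphabet and mark the leftmost letter of each of these \emph{code words}. This identifies $V$ with a subspace of $T(\Gamma)$, for an alphabet $\Gamma$. Let $\pi\co T(\Gamma)\to L$ be equal to $p$ on code words and to zero on all other words. A code word has no marked letter after the first, so
\begin{equation}\label{eq:suffix}
\pi\bigl(T_+(\Gamma)V\bigr)=0.
\end{equation}

Take disjoint copies $\Gamma_1,\Gamma_2$ of $\Gamma$. Put $T_i=T(\Gamma_i)$, $\Lambda_0=T_1\otimes T_2$, and
\[
N=T_1z_1\oplus T_2z_2\oplus\Lambda_0z_3,\qquad |z_j|=0.
\]
This is a $\Lambda_0$-module, in which $\Gamma_2$ acts by zero on the first summand and $\Gamma_1$ acts by zero on the second. Define $\theta\co N\to L$ by
\[
\theta(az_1)=\pi(a),\qquad\theta(bz_2)=\pi(b),\qquad\theta((a\otimes b)z_3)=[\pi(a),\pi(b)].
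\]
Let $\R$ be the kernel of $\theta$ on $V\oplus V\oplus(V\otimes V)\subset N$. It is definable, being a preimage of the kernel in Definition \ref{def:lb}.

\begin{lem}\label{lem:table}
\begin{enumerate}
\item[(a)] $\theta(\Lambda_0\R)=0$.
\item[(b)] Let $\phi_1,\phi_2\co V\to J$ be linear maps to a Lie algebra. Suppose that
$(v,v',x\otimes y)\mapsto\phi_1v+\phi_2v'+[\phi_1x,\phi_2y]$
vanishes on $\R$. Then $\phi_1=\phi_2=\phi p$ for a Lie map $\phi\co L\to J$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:suffix}, $\theta$ kills every product of an element of positive degree in $\Lambda_0$ with an element of $V\oplus V\oplus(V\otimes V)$. This gives (a). For (b), note that $\R$ contains $(v,-v,0)$ for all $v$, contains $(v,0,0)$ if $pv=0$, and contains $(-v,0,x\otimes y)$ if $pv=[px,py]$.
\end{proof}

Given two more alphabets $\Gamma_3,\Gamma_4$, put $F_i=\LL(\Gamma_i)$, $T_i=UF_i$ and
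\[
Q=F_1\times F_2\times F_3\times F_4,\qquad\Lambda=UQ=T_1\otimes T_2\otimes T_3\otimes T_4.
\]
In the terms of \cite{Cai23}, $\Lambda$ is the graph product of copies of $H_*(\Omega S^2;\Q)$ over a complete $4$-partite graph. We let $\Gamma_3$ and $\Gamma_4$ act on $N$ by zero.

\begin{thm}\label{thm:module}
There are alphabets $\Gamma_3,\Gamma_4$, a $\Lambda$-module $D\supset N$ and an element $\epsilon\in D$ of degree $-1$ with the following properties.
\begin{enumerate}
\item[(a)] $N\cap\Lambda\epsilon=\Lambda_0\R$.
\item[(b)] $D$ has a finite presentation with generators of degree $\leq0$ and relations of degree $\leq1$.
\item[(c)] $D$ has a finite filtration by submodules, each quotient of which is free, on finitely many elements of degree $\leq0$, over a tensor product of one or more of the $T_i$.
\end{enumerate}
\end{thm}

The proof uses weighted automata in the sense of Sch\"utzenberger \cite{Sch61}. For alphabets $\Sigma$ and $\mathsf X$, call a linear map $f\co T(\Sigma)\to T(\mathsf X)^k$ \emph{automatic} if
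\[
f(\sigma_1\cdots\sigma_n)=\nu\,\mu(\sigma_1)\cdots\mu(\sigma_n)\,\omega.
\]
Here $\nu$ is a rational row vector, each $\mu(\sigma)$ is a square matrix of linear forms in $\mathsf X$, and $\omega$ is a rational matrix with $k$ columns. The following statement is proved in Section \ref{sec:app}.

\begin{prop}\label{prop:auto}
Every definable subspace of $T_+(\mathsf X)^k$ equals $f(\ker g)$ for some alphabets $\Sigma,\Delta$ and automatic maps $f\co T(\Sigma)\to T(\mathsf X)^k$ and $g\co T(\Sigma)\to T(\Delta)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:module}]
Put $\mathsf X=\Gamma_1\sqcup\Gamma_2$. The algebra $T(\mathsf X)$ acts on every $\Lambda_0$-module. For $a\in T(\mathsf X)^3$ write $az=\sum_j a_jz_j\in N$. Apply Proposition \ref{prop:auto} to the image of $\R$ under $(v,v',x\otimes y)\mapsto(v,v',xy)$. We obtain automatic maps $f$ and $g$, with data $(\nu,\mu,\omega)$ and $(\nu',\mu',\omega')$, such that $f(\ker g)z=\R$.

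Let $\Gamma_3=\Sigma\sqcup\{\sharp\}$ and $\Gamma_4=\Delta\sqcup\{\flat\}$, and put $\Lambda_1=\Lambda_0\otimes T_4$. Consider the $\Lambda_1$-modules
\[
D_f=N\oplus\bigoplus_i\Lambda_0e_i,\qquad D_g=\Lambda_1z'\oplus\bigoplus_i\Lambda_1e'_i,
\]
where $|e_i|=|z'|=-1$, $|e_i'|=-2$, and $\Gamma_4$ acts on $D_f$ by zero. Let the letters of $\Gamma_3$ act by the $\Lambda_1$-linear operators of degree one that vanish on $N$ and on $z'$ and satisfy
\begin{align*}
\sigma e_i&=\sum_j\mu(\sigma)_{ij}e_j,&\sharp e_i&=\sum_j\omega_{ij}z_j,\\
\sigma e'_i&=\sum_j\mu'(\sigma)_{ij}e'_j,&\sharp e'_i&=\omega'_iz',
\end{align*}
for $\sigma\in\Sigma$. Since $T_3$ is free, $D=D_f\oplus D_g$ becomes a $\Lambda$-module. It is presented by the generators $z_j,z',e_i,e_i'$ and the relations that give the prescribed actions of single letters on them. This proves (b). For (c), use the three summands of $N$, the quotient $D_f/N$, and $D_g$.

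Now put $\epsilon=\sum_i\nu_ie_i+\flat\sum_i\nu_i'e_i'$. For a word $w$ in $\Sigma$, let $\bar w$ be its reverse. Then
\begin{equation}\label{eq:run}
\sharp\bar w\,\epsilon=\pm f(w)z\pm\flat g(w)z',
\end{equation}
with signs depending only on the length of $w$. Let $u$ be any other word in $\Gamma_3$. If $u$ contains $\sharp$, then $u\epsilon=0$. If it does not, then $u\epsilon$ lies in the $\Lambda_1$-span of the $e_i$ and $e'_i$, which is a complement of $N\oplus\Lambda_1z'$. Therefore an element of $N\cap\Lambda\epsilon$ has the form
\[
\xi=\sum_{a,b}a\,b\,\sharp\bar w_{a,b}\,\epsilon,
\]
where $a$ runs through the monomials of $\Lambda_0$, $b$ runs through the words in $\Gamma_4$, and $w_{a,b}\in T(\Sigma)$. We may take $\xi$, and hence each $w_{a,b}$, homogeneous.

By \eqref{eq:run}, the $z'$-component of $\xi$ is $\sum\pm a\,b\,\flat\, g(w_{a,b})z'$, and it must vanish. The letter $\flat$ does not occur in $g(w_{a,b})$, so different pairs $(a,b)$ involve different monomials. Hence every $w_{a,b}$ lies in $\ker g$. Since $\Gamma_4$ kills $N$, we get $\xi=\sum_a\pm af(w_{a,1})z\in\Lambda_0\R$. The inclusion $\R\subset\Lambda\epsilon$ also follows from \eqref{eq:run}, and (a) is proved.
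\end{proof}

Put $M=D/\Lambda\epsilon$. By Theorem \ref{thm:module} (a) and Lemma \ref{lem:table} (a), we can extend $\theta$ to a linear map
\begin{equation}\label{eq:theta}
\theta\co D\to M\to L.
\end{equation}

\section{On Higman's embedding theorem}\label{sec:emb}
\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Let $M_+\subset M$ be the submodule of elements of positive degree. The quotient $M/M_+$ is finite-dimensional and lies in degrees $\leq0$, while $\Tor_j^\Lambda(\Q,\Q)$ lies in internal degree $j$. Consider the exact sequence
\[
\Tor^\Lambda_{j+1}(\Q,M/M_+)\to\Tor^\Lambda_j(\Q,M_+)\to\Tor^\Lambda_j(\Q,M)
\]
for $j=0,1$. Together with Theorem \ref{thm:module} (b), it shows that $M_+$ has a finite presentation with generators of degree $1$ and relations of degree $2$. The Lie algebra $Q\ltimes\LL(M_+)$ is presented by the generators and relations of $Q$ together with those of $M_+$. So it is quadratic.

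The map
\[
\rho\co (T_1)_+\otimes (T_2)_+\to\LL(M_+),\qquad a\otimes b\mapsto(a\otimes b)z_3-[az_1,bz_2],
\]
is $\Lambda$-linear, because $\Gamma_2$ kills $az_1$ and $\Gamma_1$ kills $bz_2$. This is the reason for taking two copies of $\Gamma$. The source of $\rho$ is generated by finitely many elements of degree $2$. Hence
\[
H=Q\ltimes J,\qquad J=\LL(M_+)/(\im\rho),
\]
is quadratic.

The maps $v\mapsto vz_1$ and $v\mapsto vz_2$ from $V$ to $J$ satisfy the hypothesis of Lemma \ref{lem:table} (b), since $\R$ vanishes in $M$. They give a Lie map $\phi\co L\to J$. On the other hand, \eqref{eq:theta} extends to a Lie map $\LL(M_+)\to L$, which kills $\im\rho$ by the definition of $\theta$. The induced map $J\to L$ sends $\phi(pv)=vz_1$ to $pv$. Therefore $\phi$ is injective.
\end{proof}

\section{On the retraction}\label{sec:ret}
The retraction $J\to L$ above does not extend to $H$ by sending $Q$ to zero, because the code words are produced by the action of $Q$. We could repair this by tensoring all modules with a free module $\Psi$, since a linear map on a module $C$ extends to an invariant map on $\Psi\otimes C$. However, this destroys finiteness. We shall restore it by placing $\Psi$ inside a suitable complex $\Phi$.

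\subsection{Small modules}
Let $G$ be a Lie algebra and $C$ a dg $G$-module that is bounded below. We write $H_*(G;C)=\Tor^{UG}(\Q,C)$, graded by total degree. Call $C$ \emph{$n$-small} over $G$ if $H_*(G;C)$ is finite-dimensional and vanishes above degree $n$. Extensions of $n$-small modules are $n$-small. If $C$ is $n$-small over $G$ and $C'$ is $n'$-small over $G'$, then $C\otimes C'$ is $(n+n')$-small over $G\times G'$.

Suppose that $G$ acts by derivations on a dg Lie algebra $\J$ that is free as a graded Lie algebra. The Chevalley--Eilenberg complex of $G\ltimes\J$ is $C_*(G;C_*\J)$. The natural map $C_*\J\to\Q\oplus s(\J/[\J,\J])$ is a quasi-isomorphism \cite[Proposition 22.8]{FHT01}. Thus the Chevalley--Eilenberg homology of $G\ltimes\J$ is
\begin{equation}\label{eq:CE}
H_*(G;\Q)\oplus H_{*-1}(G;\J/[\J,\J]).
\end{equation}

For a chain complex $C$, let $\tau C$ be the subcomplex formed by $C_{\geq2}$ and the cycles of degree $1$. The functor $\tau$ preserves quasi-isomorphisms, and it takes dg $G$-modules to dg submodules.

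\begin{lem}\label{lem:trunc}
Suppose that $\Q$ is $m$-small over $G$. If $C$ is of finite type and $(m-1)$-small, then $\tau C$ is $(m-1)$-small.
\end{lem}
\begin{proof}
The homology of $C/\tau C$ is finite-dimensional and lies in degrees $\leq0$. It has a finite filtration with trivial quotients, so $C/\tau C$ is $m$-small. Now use the long exact sequence.
\end{proof}

\subsection{A complex with a free module in its homology}
\begin{lem}\label{lem:Phi}
Let $F$ be the free Lie algebra on an alphabet, and let $T=UF$. There are a surjection $G\to F$ of Lie algebras of finite type, and a dg $G$-module $\Phi$ that is bounded below and of finite type, with the following properties.
\begin{enumerate}
\item[(a)] $\Q$ is $4$-small over $G$. The module $\Phi\otimes T$, with the diagonal action, is $(-1)$-small.
\item[(b)] The module of cycles of $\Phi$ is a direct sum $\Psi\oplus\Omega$ of $G$-modules, where $\Psi=UG\,\psi$ is free on an element $\psi$ of degree $0$, and $\Omega$ contains all boundaries.
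\end{enumerate}
\end{lem}
\begin{proof}
Let $F'$ be free on a letter $c$ and on copies $\gamma'$ of the letters $\gamma$ of $F$. Put $B=F\times F'$. Let $E_0=UF'\zeta$ be a free $F'$-module with $|\zeta|=1$. Make it a $B$-module by letting $\gamma$ act as the $UF'$-linear operator with $\zeta\mapsto\gamma'\zeta$. For a word $a$ in $UF'$ we have
\[
a\,\gamma_n\cdots\gamma_1\cdot c\zeta=\pm a\,c\,\gamma_1'\cdots\gamma_n'\zeta.
\]
The word on the right determines $a$ and the $\gamma_i$, by the position of its last $c$. So $E_1=UB\,c\zeta$ is a free $UB$-module. Put
\[
E=E_0/E_1,\qquad G=B\ltimes\LL(E),
\]
with the projection $G\to F$.

The homology $H_*(B;E_0)=H_*(F;\Q\zeta)$ is finite-dimensional and lies in degrees $1$ and $3$. The homology $H_*(B;E_1)$ is $\Q$ in degree $2$. Hence $E$ is $3$-small over $B$, and $\Q$ is $4$-small over $G$ by \eqref{eq:CE}.

For a $B$-module $C$ put $\Ind C=UG\otimes_{UB}C=T(E)\otimes C$. The $B$-map $E_0\to E\subset T(E)=\Ind\Q$ induces an exact sequence of $G$-modules
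\[
0\to\Ind E_1\to\Ind E_0\xrightarrow{\ \partial\ }\Ind\Q\to\Q\to0.
\]
Let $\Phi$ be the two-term complex given by $\partial$, regraded so that $\psi=c\zeta$ has degree $0$. Then $\zeta\in\Ind E_0$ has degree $-1$, and $1\in\Ind\Q$ has degree $-3$. Property (b) holds with $\Psi=\Ind E_1$ and $\Omega=\Ind\Q$.

Finally, $T=UB\otimes_{UF'}\Q$. Two applications of the tensor identity and Shapiro's lemma give
\[
H_*(G;\Ind C\otimes T)=H_*(B;C\otimes T)=H_*(F';C).
\]
For $C=E_0$ this is $\Q\zeta$. For $C=\Q$ it is finite-dimensional, in degrees $-3$ and $-1$ after the regrading. This proves (a).
\end{proof}

Apply the lemma to $F_1,\ldots,F_4$, and denote the results by $G_i,\Phi_i,\Psi_i,\Omega_i,\psi_i$. From now on
\[
G=\prod_{i=1}^4G_i,\qquad\Phi=\bigotimes_{i=1}^4\Phi_i,\qquad\Psi=\bigotimes_{i=1}^4\Psi_i=UG\,\psi,\qquad\psi=\bigotimes_{i=1}^4\psi_i.
\]
Over $G$, the module $\Q$ is $16$-small and $\Phi\otimes\Lambda$ is $(-4)$-small.

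Let $Y=D\oplus\Lambda\hat\epsilon$ be the dg $\Lambda$-module obtained by adjoining a free generator $\hat\epsilon$ of degree $0$ with $d\hat\epsilon=\epsilon$. By Theorem \ref{thm:module} (c), $D$ is $6$-small over $Q$. Indeed, the homology of each quotient in the filtration is the homology of a product of at most three of the $F_i$, with finite-dimensional coefficients in degrees $\leq0$. So the minimal free resolution of $D$ has finitely many generators, all of total degree $\leq6$. It follows that
\begin{equation}\label{eq:small}
\Phi\otimes Y\text{ is $2$-small over }G.
\end{equation}

\subsection{The model}
It will be useful to let the complexes $\Phi_i$ vary. Let $\Theta_i$ be a chain complex of vector spaces containing $\Psi_i$ as a subcomplex, for $i=1,\ldots,4$, and put $\Theta=\bigotimes_i\Theta_i$. Define
\[
P_0=\tau(\Theta\otimes Y),\qquad P_1=\tau(\Theta_1\otimes T_1),\qquad P_2=\tau(\Theta_2\otimes T_2),
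\]
and
\[
S=\bigl((P_1\otimes\Psi_2)\oplus(\Psi_1\otimes P_2)\oplus(P_1\otimes P_2)\bigr)\otimes\Psi_3\otimes\Psi_4.
\]
After reordering the factors, the three summands of $S$ lie in $\Theta\otimes T_1z_1$, $\Theta\otimes T_2z_2$ and $\Theta\otimes\Lambda_0z_3$. Since $S$ is concentrated in positive degrees, this gives a chain map
\[
\beta\co S\to\tau(\Theta\otimes N)\subset P_0.
\]
A second chain map
\[
\alpha\co S\to\LL(P_1\oplus P_2)
\]
applies the augmentation $\Psi_i\to\Q$, $\psi_i\mapsto1$, to every factor $\Psi_i$, and the bracket to $P_1\otimes P_2$. We define
\[
\J(\Theta)=\LL(P_0\oplus P_1\oplus P_2\oplus sS),\qquad d(sx)=\alpha x-\beta x-s\,dx,
\]
with the given differentials on the $P_j$.

This dg Lie algebra is functorial for chain maps of the $\Theta_i$ that fix the $\Psi_i$. If the $\Theta_i$ are dg $G_i$-modules containing $\Psi_i$ as submodules, then $\alpha$ and $\beta$ are equivariant. In that case $G$ acts on $\J(\Theta)$ by derivations, and equivariant maps of the $\Theta_i$ induce equivariant maps.

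\begin{lem}\label{lem:qi}
Quasi-isomorphisms $\Theta_i\to\Theta_i'$ fixing the $\Psi_i$ induce a quasi-isomorphism $\J(\Theta)\to\J(\Theta')$.
\end{lem}
\begin{proof}
Filter by the number of letters from $sS$. The filtration is finite in each degree. Its associated graded object is the free Lie algebra on the direct sum of the complexes $P_0,P_1,P_2,sS$. Over $\Q$, the functors $\otimes$, $\tau$ and $\LL$ preserve quasi-isomorphisms.
\end{proof}

\begin{prop}\label{prop:finite}
There is a finite complex $X$ of dimension at most $16$ with $L_X\cong G\ltimes H(\J(\Phi))$.
\end{prop}
\begin{proof}
Take $\Theta_i=\Phi_i$. By \eqref{eq:small} and Lemma \ref{lem:trunc}, $P_0$ is $15$-small over $G$. For $i=1,2$, the module $P_i$ is $3$-small over $G_i$ by Lemmas \ref{lem:Phi} and \ref{lem:trunc}. Hence it is $15$-small over $G$. Each $\Psi_i$ is $0$-small over $G_i$, so $S$ is $6$-small over $G$.

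Thus the abelianization of $\J(\Phi)$ is $15$-small. By \eqref{eq:CE}, the Chevalley--Eilenberg homology of $G\ltimes\J(\Phi)$ is finite-dimensional and vanishes above degree $16$. The homology Lie algebra of $G\ltimes\J(\Phi)$ is $G\ltimes H(\J(\Phi))$.
\end{proof}

\subsection{The homology}
Call a linear map from a $G$-module $C$ to $L$ \emph{invariant} if it vanishes on $G\cdot C$. The diagonal module $\Psi\otimes C$ is free on $\psi\otimes C$. So every linear map $h\co C\to L$ has a unique invariant extension
\[
\tilde h\co\Psi\otimes C\to L,\qquad\tilde h(\psi\otimes x)=h(x).
\]
The same holds for $G_i$ and $\Psi_i$.

\begin{lem}\label{lem:Pi}
There is an invariant map of dg Lie algebras $\Pi\co\J(\Psi)\to(L,0)$ such that $\Pi(\psi_1\otimes v)=p(v)$ for $v\in V$.
\end{lem}
\begin{proof}
Extend \eqref{eq:theta} by zero on $\Lambda\hat\epsilon$ to a chain map $\theta\co Y\to L$. Define $\Pi$ to be $\tilde\theta$ on $P_0$, to be $\tilde\pi$ on $P_1$ and $P_2$, and to be zero on $sS$. It is invariant on generators, hence everywhere by the Leibniz rule.

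Clearly $\Pi d$ vanishes on the $P_j$, so it remains to check that $\Pi\alpha=\Pi\beta$. Here $S\subset\Psi\otimes N$, and $\Pi\beta$ is the restriction of $\tilde\theta$. The formula for $\Pi\alpha$, in terms of $\tilde\pi$, the augmentations and the bracket of $L$, also defines an invariant map on all of $\Psi\otimes N$. On $\psi\otimes N$ this map is $\theta$. So it equals $\tilde\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (3)]
Let $X$ be as in Proposition \ref{prop:finite}. Choose linear retractions $r_i\co\Phi_i\to\Psi_i$ that vanish on $\Omega_i$. They kill all boundaries, so they are chain maps and induce $r\co\J(\Phi)\to\J(\Psi)$. They are not equivariant, but we claim that the Lie map
\[
\Pi_*r_*\co H(\J(\Phi))\to L
\]
is invariant.

Let $\Phi_i'=\Psi_i\oplus\Omega_i$ be the submodule of cycles, and let $j\co\J(\Phi')\to\J(\Phi)$ be the induced equivariant map. The restriction of $r_i$ to $\Phi_i'$ is equivariant, so $\Pi rj$ is invariant. Choose a complement $\Omega_i^{\circ}$ of the boundaries in $\Omega_i$. The inclusion $\Psi_i\oplus\Omega_i^{\circ}\to\Phi_i$ is a quasi-isomorphism, and it factors through $\Phi'_i$. By Lemma \ref{lem:qi}, $j_*$ is surjective. For $g\in G$ and $x\in H(\J(\Phi'))$ we have
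\[
\Pi_*r_*(g\cdot j_*x)=(\Pi rj)_*(g\cdot x)=0,
\]
which proves the claim. Therefore $\Pi_*r_*$ extends, by zero on $G$, to a Lie map $L_X\to L$.

It remains to construct a section. For $v\in V$ and $i=1,2$, let $\phi_i(v)\in H(\J(\Phi))$ be the class of the cycle $\psi_i\otimes v\in P_i$. Let $\xi=(v,v',\sum x\otimes y)$ be an element of $\R$. Then $\psi\otimes\xi$ is a cycle of $S$, and its images under $\alpha$ and $\beta$ are homologous in $\J(\Phi)$. The first image represents
\[
\phi_1v+\phi_2v'+\sum[\phi_1x,\phi_2y].
\]
The second is a boundary in $P_0$, because $\xi\in\Lambda\epsilon$ is a boundary of positive degree in $Y$. Lemma \ref{lem:table} (b) now gives a Lie map $\phi\co L\to H(\J(\Phi))\subset L_X$ with $\phi p=\phi_1$. Finally,
\[
\Pi_*r_*\phi(pv)=\Pi(\psi_1\otimes v)=pv,
\]
so $L$ is a retract of $L_X$.
\end{proof}

\section{On universal complexes}\label{sec:univ}
For odd $q$, multiplying degrees by $q$ preserves parities, so $L^{(q)}$ is again a graded Lie algebra. Some rescaling is needed in the next theorem, because the homotopy Lie algebra of a finite complex has finite type.

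\begin{thm}\label{thm:univ}
There are finite complexes $X_{16}$ and $X_4$ of dimensions at most $16$ and $4$, and a closed simply connected smooth $6$-manifold $X_6$, with the following property. Let $L$ be linearly bounded, for instance $L=L_X$ for a finite complex $X$. Then, for all sufficiently large odd $q$, the Lie algebra $L^{(q)}$ is a retract of $L_{X_{16}}$ and embeds in both $L_{X_4}$ and $L_{X_6}$.
\end{thm}
\begin{proof}
A \emph{description} is a binary string $e$ that specifies two things. The first is a finite set of generators $W_e$, with their degrees written in unary. The second is a derivation $d_e$ of $T(W_e)$ of degree $1$ or $-1$, whose values on the generators are given as integer combinations of nonempty words. Descriptions can be recognized in linear space. Put
\[
Z_e=\LL(W_e)\cap\ker d_e,\qquad B_e=Z_e\cap d_e\LL(W_e).
\]
Then $B_e$ is an ideal of $Z_e$, whether or not $d_e^2=0$, and every $L_X$ is isomorphic to some $Z_e/B_e$. Consider
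\[
L_\infty=\bigoplus_{(e,q)}(Z_e/B_e)^{(q)},\qquad V=\bigoplus_{(e,q)}T_+(W_e)^{(q)},
\]
where $q$ is odd and at least the length $|e|$ of $e$.

A basis element of $V$ in degree $qn$ consists of $e$, $q$ and a word of degree $n$. It takes $O(n|e|+q)=O(qn)$ digits, so $V$ is coded. Entries of the commutator, of the map \eqref{eq:bracketing} and of $d_e$ are computed from these data in space $O(qn)$, uniformly in $e$. As before, we regrade the source or the target of $d_e$. By Lemmas \ref{lem:closure} and \ref{lem:subq}, $L_\infty$ is linearly bounded.

By Theorem \ref{thm:main} (3), $L$ is a retract of some $Z_e/B_e$. So $L^{(q)}$ is a retract of $L_\infty$ for all odd $q\geq|e|$. We obtain $X_{16}$ by applying Theorem \ref{thm:main} (3) to $L_\infty$. We obtain $X_4$ by applying Theorem \ref{thm:main} (2), followed by Lemaire's construction.

Let $A=H^*(X_4;\Q)$, and form the square-zero extension $A\oplus A^\vee$, where $(A^\vee)^j$ is dual to $A^{6-j}$. This is an evenly graded Poincar\'e duality algebra of dimension $6$, so it is determined by a cubic form on its part of degree two. Scale the corresponding trilinear form so that its values on a lattice are divisible by $6$. By Wall \cite{Wal66}, the form is then realized by a closed simply connected spin $6$-manifold $X_6$ with $p_1=0$ and $b_3=0$. Both $X_4$ and $X_6$ are formal \cite{NM78}, and $A$ is a retract of $A\oplus A^\vee$. Hence $L_{X_4}$ is a retract of $L_{X_6}$.
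\end{proof}

\begin{remark}
The dimensions $4$ and $6$ cannot be lowered. A finite complex of dimension at most $3$ is rationally a wedge of spheres, so its homotopy Lie algebra is free. A closed simply connected manifold of dimension at most $5$ is obtained from such a complex by attaching one cell. By Halperin and Lemaire \cite{HL87}, this cell is inert unless the cohomology is generated by one element. So the homotopy Lie algebra has either global dimension at most $2$ or dimension at most $2$. In none of these cases does it contain an abelian Lie algebra on three even generators.
\end{remark}

\begin{remark}
Derivations of degree $1$ were allowed in order to include local rings. Let $(A,\mathfrak m)$ be a finite-dimensional commutative local $\Q$-algebra with residue field $\Q$. Its homotopy Lie algebra $\pi^*(A)$ is the homology of $\LL(\mathfrak m^*)$, with the differential dual to the multiplication. So it is one of the $Z_e/B_e$. By L\"ofwall \cite{Lof86}, a quadratic Lie algebra embeds in the homotopy Lie algebra of a local ring with $\mathfrak m^3=0$. Hence there is one such ring whose homotopy Lie algebra contains $\pi^*(A)^{(q)}$, for every $A$ and all large odd $q$.
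\end{remark}

\section{Appendix: linear systems defined by finite automata}\label{sec:app}
We use tape compression and the basic properties of regular languages, for which see \cite{HU79}. A set $\mathcal P$ of pairs of words of equal length is \emph{regular} if a finite automaton, reading both words in step, accepts exactly the pairs in $\mathcal P$. For such a set the map
\begin{equation}\label{eq:regular}
w\mapsto\sum_{(w,v)\in\mathcal P}v
\end{equation}
is automatic. To see this, take the automaton deterministic. Let $\mu(\sigma)_{ij}$ be the sum of the letters $x$ such that $(\sigma,x)$ leads from state $i$ to state $j$, and let $\nu$ and $\omega$ indicate the initial and the accepting states. Block sums of matrices show that linear combinations and tuples of automatic maps are automatic.

\begin{proof}[Proof of Proposition \ref{prop:auto}]
Let the subspace be $f_0(\ker g_0)$. Write the basis elements of degree $n$ in the source and the target of $g_0$ as words of length $n$ in disjoint alphabets $\mathsf A$ and $\mathsf B$. Extend $h=(f_0,g_0)$ by zero to the other words in $\mathsf A$. We obtain an effective map
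\[
h\co T_+(\mathsf A)\to O=T_+(\mathsf X)^k\oplus T_+(\mathsf B),
\]
and our subspace is $\im h\cap T_+(\mathsf X)^k$.

Consider the following deterministic machine. On input $u\in\mathsf A^n$, it runs through all basis elements $v$ of $O_n$ and computes the coefficient $m$ of $v$ in $h(u)$. It then enters a \emph{report state} exactly $|m|$ times, with the word $v$ written on a separate track. The report state records the sign of $m$ and the summand of $O$ that contains $v$. After the last $v$ the machine halts. By tape compression we may assume that it uses one tape of exactly $n$ cells, with marked ends.

A configuration is then a word of length $n$ in an alphabet $\mathsf K$, with the state written at the position of the head. For an arbitrary word $c\in\mathsf K^n$, let $o(c)=\pm v\in O_n$ be the signed element that $c$ reports, and let $c^+$ be the next configuration. If $c$ reports nothing, put $o(c)=0$. If $c$ is not a configuration or admits no move, then $c^+$ is undefined. For the run $c_0,c_1,\ldots,c_l$ from the initial configuration $c_0=c(u)$ we have
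\begin{equation}\label{eq:report}
h(u)=\sum_{t=0}^lo(c_t).
\end{equation}
The $c_t$ are distinct, so $l<b^n$, where $b=|\mathsf K|$.

Runs from other words might contain cycles, so we add a clock. Put
\[
\mathsf K'=\mathsf K\times\{0,\ldots,b-1\},\qquad\Sigma=\mathsf A\sqcup\mathsf K',\qquad\Delta=\mathsf B\sqcup\mathsf K'.
\]
A word of length $n$ in $\mathsf K'$ is a pair $\langle c,t\rangle$, where $c\in\mathsf K^n$ and $0\leq t<b^n$ is written in base $b$. Define
\[
h'=(f,g)\co T(\Sigma)\to T(\mathsf X)^k\oplus T(\Delta)
\]
on nonempty words in $\mathsf A$ and in $\mathsf K'$ by
\begin{align*}
h'(u)&=\langle c(u),0\rangle,\\
h'\langle c,t\rangle&=\langle c,t\rangle-o(c)-\langle c^+,t+1\rangle.
\end{align*}
The last term is omitted if $c^+$ is undefined or $t=b^n-1$. On all other words, put $h'=0$.

A finite automaton can check that a word is the initial configuration of another word, compare a track with a word, check one move of the machine, and check the addition of one in base $b$. So every component of $h'$ is a linear combination of maps of the form \eqref{eq:regular}. Hence $f$ and $g$ are automatic.

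Let $K$ be the span of the vectors $h'\langle c,t\rangle$. In a nontrivial linear combination of them, the terms $\langle c,t\rangle$ with the least $t$ cannot cancel. Therefore $K\cap O=0$. Summing along a run and using \eqref{eq:report}, we see that $h'(u)\equiv h(u)$ modulo $K$. Consequently $\im h'=\im h\oplus K$ and $\im h'\cap O=\im h$. It follows that
\[
f(\ker g)=\im h'\cap T(\mathsf X)^k=\im h\cap T_+(\mathsf X)^k=f_0(\ker g_0).\qedhere
\]
\end{proof}

\end{document}
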